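\documentclass[letterpaper,11pt]{article}

\usepackage{times}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm, enumerate}

\newtheorem{defin}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corol}{Corollary}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}

\begin{document}

\title{Quantum capacity thresholds and channel domination with side information}
\author{Claude}
\date{Autonomous unpublished manuscript}
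\maketitle

\begin{abstract}
The quantum capacity of the dephrasure channel is known to vanish somewhere between the threshold of the single-letter coherent information and the threshold of antidegradability \cite{LLS18}. We show that it vanishes at the former. With dephasing probability $p$ and erasure probability $q$, the quantum and private capacities are positive if and only if $q<(1-q)(1-2p)^2$. For the depolarizing channel assisted by erasure channels, the corresponding window closes at the other end. Every depolarizing channel and every qubit Pauli channel that is not antidegradable has positive quantum capacity when used together with an arbitrarily lossy erasure channel of large enough dimension. For the qubit depolarizing channel, the assisted threshold is therefore exactly $1/4$. Its unassisted threshold remains open.

Both results come from comparing the receiver with the environment through a potential function, one channel use at a time, which resembles the way that \cite{ACGP21} compares two degraded tree channels. We prove that this comparison is exact: a channel cannot be activated by erasure channels if and only if its potential is dominated by that of its environment for all side information.
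\end{abstract}

\section{Introduction}

The quantum capacity $Q$ and the private capacity $P$ of a channel are given by optimizations over unboundedly many uses \cite{Dev05,CWY04}. Even their positivity cannot be read off from a bounded number of uses in general; see \cite{CEM15} for $Q$. A channel is usually shown to have $Q=0$ either because it is antidegradable, meaning that the environment can simulate the receiver, or because it is PPT \cite{SS12}. For several basic noise models, this leaves an interval of noise levels where no code is known and neither argument applies. We close two such intervals.

\paragraph{The dephrasure threshold.} The dephrasure channel applies a phase flip to a qubit with probability $p\le\frac12$ and then erases it with probability $q$. Put $\theta=1-2p$. Leditzky, Leung and Smith \cite{LLS18} introduced this channel as a simple example of superadditive coherent information. They showed that
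\begin{align}\label{eq:window}
Q>0\quad\text{for } q<\frac{\theta^2}{1+\theta^2},\qquad\qquad Q=0\quad\text{for } q\ge\frac{\theta}{1+\theta},
\end{align}
the second statement by antidegradability. At $p=\frac14$, for example, this leaves $q\in[\frac15,\frac13)$ undecided. Better multi-letter codes were found in \cite{BL20}, and it is natural to ask whether superadditivity can raise the threshold, as it does for the depolarizing channel \cite{DSS98}. We prove that it cannot.

\paragraph{The assisted depolarizing threshold.} The qubit depolarizing channel with error probability $p$ is antidegradable for $p\ge\frac14$ \cite{BDE98}, while known codes reach $p\approx0.19$ \cite{DSS98}. Smith, Smolin and Winter \cite{SSW08} introduced the capacity $Q_{ss}$ with free use of symmetric channels, such as the $50\%$ erasure channel. Such helpers have no capacity themselves, but they can activate other channels \cite{SY08,BOS12}. For the depolarizing channel, the largest range of $Q_{ss}>0$ that we know of is $p\lesssim0.219$, obtained by combining \cite{SY08} with the private codes of \cite{KR08}. We prove that the true range is $p<\frac14$.

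\paragraph{From capacities to a potential.} Our method has parallels in the work of Abbe, Cornacchia, Gu and Polyanskiy \cite{ACGP21} on broadcasting on trees. They regard the root observed with and without the leaves as two channels, one degraded from the other, and compare them by a convex potential. Two steps of their argument have analogues here.
\begin{enumerate}
\item For a degraded pair, the gap in potential controls the squared distance between the two optimal estimators. A zero gap means that the extra observation is irrelevant \cite[Proposition 2]{ACGP21}.
\item The gap for a product of observations is bounded by exchanging one factor at a time, with the others kept as side information. A noisy edge then contributes the factor $\theta^2$ \cite[Proposition 3]{ACGP21}.
\end{enumerate}
We compare the receiver and the environment of a quantum channel. Our potential is a noncommutative $\chi^2$-information, and the relative entropy is an integral of it.

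\paragraph{Contraction and irrelevance.} For the dephrasure channel our argument resembles the second step. Dephasing contracts the potential by $\theta^2$, whereas simulation of one channel by another only yields the factor $\theta$. This difference is exactly the window in \eqref{eq:window}.

For the depolarizing channel we use the first step. At the antidegradability threshold, the environment holds a clone of the receiver's system and one more system $C$. We find side information for which $C$ is irrelevant, so that the potential gap is zero. Any decrease of the noise then puts the receiver strictly ahead. It remains to turn an advantage in potential into an advantage in entropy. This is the main technical step, and it is done by enlarging the side information so that the integral concentrates on a single potential.

\subsection{Novelty and comparison to the literature}

To our knowledge, the following are new: (a) the exact threshold of the dephrasure channel; (b) the exact assisted thresholds of depolarizing and Pauli channels; (c) the necessity of the potential inequality in Theorem~\ref{thm:criterion}, which holds for every channel.

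The comparison of mutual informations one coordinate at a time goes back to the less noisy order of K\"orner and Marton \cite{KM77}. Quantum versions, and the fact that they force capacities to vanish, appear in \cite{Wat12,CLS17,HRF22}. Classically, the less noisy order is equivalent to domination in $\chi^2$-divergence \cite{MP18}, and the constant $\theta^2$ is that of \cite{EKPS00}. The integral formula we use is due to Kosaki \cite{Kos86}; see also \cite{LR99}. The last step of our activation argument is the construction of Smith and Yard \cite{SY08}.

The closest work is that of Zhu and Wang.\footnote{The two preprints \cite{ZW26a,ZW26b} are described from memory. No proof below relies on them.} In \cite{ZW26a} they exhibit a qutrit channel with $P=0$ that is neither antidegradable nor PPT. They lift the receiver's observables to observables of the environment with the same mean and a smaller second moment. The sufficiency half of Theorem~\ref{thm:criterion} is essentially their argument, and the maps in Section~\ref{sec:dephrasure} are lifts of this kind. In \cite{ZW26b} they activate the private capacity of a particular channel with an erasure channel. Here we obtain sharp thresholds for standard noise models, and a condition that is necessary as well as sufficient.

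\section{Results: Domination and Capacity Thresholds}

\paragraph{Channels with side information.} All systems are finite dimensional, logarithms are natural, and $S$ is the von Neumann entropy. A channel $\cN(\rho)=\tr_E V\rho V^\dagger$ from $A$ to $B$ has the complement $\cN^c(\rho)=\tr_B V\rho V^\dagger$. It is \emph{antidegradable} if $\cN=\Psi\circ\cN^c$ for some channel $\Psi$. Channels act as the identity on any additional system $R$, and $\Phi^*$ denotes the adjoint of $\Phi$. The erasure channel on $\bC^N$ is $\cE_{\epsilon,N}=(1-\epsilon)\id\oplus\,\epsilon\tr$. Its complement is $\cE_{1-\epsilon,N}$, and it is antidegradable for $\epsilon\ge\frac12$. The coding theorems we use are stated in Appendix~\ref{apx:prelim}.

We call $\cN$ \emph{inert} if $P(\cN\otimes\cA)=0$ for every antidegradable $\cA$. An inert channel has $P=Q=Q_{ss}=0$. We say that $\cN$ \emph{can be activated} if for every $\epsilon<1$ there is an $N$ with $Q(\cN\otimes\cE_{\epsilon,N})>0$. Taking $\epsilon=\frac12$, such a channel has $Q_{ss}>0$ and is not inert.

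\begin{thm}\label{thm:dephrasure}
Let $p\in[0,\frac12]$, $q\in[0,1]$, $\theta=1-2p$, and let
\[
\cM(\rho)=(1-q)\big((1-p)\rho+pZ\rho Z\big)\oplus q\tr\rho
\]
be the dephrasure channel. If $q\ge(1-q)\theta^2$, then $\cM$ is inert, and in particular $P(\cM)=Q(\cM)=0$. Otherwise $P(\cM)\ge Q(\cM)>0$.
\end{thm}

The depolarizing channel on $\bC^d$ is $\cD_\lambda(\rho)=\lambda\rho+(1-\lambda)\tr(\rho)I/d$, with $\lambda\in[0,1]$. A qubit Pauli channel is $\rho\mapsto\sum_kp_k\sigma_k\rho\sigma_k^\dagger$, where $(\sigma_0,\dots,\sigma_3)=(I,X,XZ,Z)$. Composing with a Pauli unitary, we may assume that $p_0$ is the largest probability.

\begin{thm}\label{thm:depol}
The following hold.
\begin{enumerate}[(i)]
\item For every $d\ge2$, the channel $\cD_\lambda$ can be activated if $\lambda>\frac{d+2}{2(d+1)}$, and is antidegradable otherwise.
\item A qubit Pauli channel can be activated if $\sqrt{p_0}>\sqrt{p_1}+\sqrt{p_2}+\sqrt{p_3}$, and is antidegradable otherwise.
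\end{enumerate}
\end{thm}

The antidegradable halves are known \cite{BDE98,Wer98,Cer00}, and we recover them along the way. Both theorems rest on the following property.

\begin{defin}[Potential and domination]
A \emph{test} is a triple $(\alpha,\beta,Y)$ of operators on $AR$, for some system $R$, with $\alpha,\beta$ positive definite. For a channel $\Phi$ with input $A$, and an operator $H$ on its output and $R$, put
\[
\|H\|_\Phi^2=\tr\Phi(\alpha)HH^\dagger+\tr\Phi(\beta)H^\dagger H,\qquad
J_\Phi(H)=2\re\tr H^\dagger\Phi(Y)-\|H\|_\Phi^2 .
\]
The \emph{potential} is $F_\Phi=F_\Phi(\alpha,\beta,Y)=\max_HJ_\Phi(H)$, and a maximizer is an \emph{optimal estimator}. A channel $\cN$ is \emph{dominated} if $F_\cN\le F_{\cN^c}$ for every test.
\end{defin}

\begin{thm}\label{thm:criterion}
For any channel $\cN$ the following are equivalent.
\begin{enumerate}[(i)]
\item $\cN$ is dominated.
\item $I(U;BR)\le I(U;ER)$ for every input state on $UAR$.
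\item $\cN$ is inert.
\end{enumerate}
If they fail, then $\cN$ can be activated.
\end{thm}

\begin{corol}
The qubit depolarizing channel with error probability $p\le\frac34$ has $Q_{ss}>0$ if and only if $p<\frac14$. The channel with independent bit and phase flips, each of probability $p\le\frac12$, has $Q_{ss}>0$ if and only if $p<\frac12-\frac1{2\sqrt2}\approx0.1464$.
\end{corol}
\begin{proof}
Antidegradable channels are inert. In Theorem~\ref{thm:depol}(ii), the condition reads $\sqrt{1-p}>\sqrt{3p}$ for the first channel and $1-2p>2\sqrt{p(1-p)}$ for the second.
\end{proof}

We derive Theorems~\ref{thm:dephrasure} and~\ref{thm:depol} from Theorem~\ref{thm:criterion}, which is proved in Section~\ref{sec:criterion}. Elementary properties of the potential are collected in Lemma~\ref{lem:basic} of Appendix~\ref{apx:prelim}. We often use that
\begin{align}\label{eq:heis}
J_\Phi(H)=2\re\tr\Phi^*(H)^\dagger Y-\tr\alpha\,\Phi^*(HH^\dagger)-\tr\beta\,\Phi^*(H^\dagger H).
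\end{align}

\section{Proof of Theorem \ref{thm:dephrasure}}\label{sec:dephrasure}

Let $\cZ$ be the channel that multiplies the off-diagonal entries of a qubit by $\theta$, and let $\Delta$ be the channel that sets them to zero. Choose unit vectors $\phi_0,\phi_1\in\bC^2$ with $\langle\phi_0|\phi_1\rangle=\theta$, and put $\cC(\rho)=\sum_x\bra x\rho\ket x\proj{\phi_x}$. Consider the isometry
\[
\ket x\mapsto\sqrt{1-q}\,\ket x_B\ket{\phi_x}_E+\sqrt q\,\ket{\mathrm e}_B\ket x_E,
\]
where $\ket{\mathrm e}$ is the erasure flag and the vectors $\ket{\phi_x}_E$ and $\ket x_E$ lie in orthogonal summands of $E$. It shows that
\begin{align}\label{eq:dilation}
\cM=(1-q)\cZ\oplus q\tr,\qquad\cM^c=(1-q)\cC\oplus q\id .
\end{align}

\begin{prop}\label{prop:contraction}
For every test,
\begin{align}
F_\cZ&\le\theta^2F_{\id}+(1-\theta^2)F_\Delta,\label{eq:upper}\\
F_\cC&\ge\theta^2F_{\tr}+(1-\theta^2)F_\Delta.\label{eq:lower}
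\end{align}
\end{prop}
\begin{proof}
For \eqref{eq:upper} we may assume $\theta>0$, since otherwise $\cZ=\Delta$. Split an operator $H$ on $AR$ as $H_d+H_o$, its diagonal and off-diagonal parts in the qubit. Put $G=H_d+H_o/\theta$. Then
\[
\cZ^*(H)=H_d+\theta H_o=\theta^2G+(1-\theta^2)H_d .
\]
Because $A$ is a qubit, $H_o^\dagger H_o$ is diagonal. Hence
\[
\cZ^*(H^\dagger H)=H_d^\dagger H_d+H_o^\dagger H_o+\theta(H_d^\dagger H_o+H_o^\dagger H_d)=\theta^2G^\dagger G+(1-\theta^2)H_d^\dagger H_d,
\]
and likewise for $HH^\dagger$. By \eqref{eq:heis}, $J_\cZ(H)=\theta^2J_{\id}(G)+(1-\theta^2)J_\Delta(H_d)$. This proves \eqref{eq:upper}.

For \eqref{eq:lower}, let $H_*$ be an optimal estimator for the channel $\tr$, so that $H_*$ acts on $R$ alone. By Lemma~\ref{lem:basic}(i), $\Delta$ has an optimal estimator of the form $H_d=\sum_x\proj x\otimes H_x$. Let $\Pi_x=I-\proj{\phi_{1-x}}$, and define
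\[
K=I\otimes H_*+\sum_{x\in\{0,1\}}\Pi_x\otimes(H_x-H_*).
\]
Since $\Pi_{1-x}\ket{\phi_x}=0$,
\[
K(\ket{\phi_x}\otimes I_R)=(I-\Pi_x)\ket{\phi_x}\otimes H_*+\Pi_x\ket{\phi_x}\otimes H_x .
\]
The vectors $(I-\Pi_x)\ket{\phi_x}$ and $\Pi_x\ket{\phi_x}$ are orthogonal, with squared norms $\theta^2$ and $1-\theta^2$. Therefore
\[
\bra{\phi_x}K\ket{\phi_x}=\theta^2H_*+(1-\theta^2)H_x,\qquad
\bra{\phi_x}K^\dagger K\ket{\phi_x}=\theta^2H_*^\dagger H_*+(1-\theta^2)H_x^\dagger H_x .
\]
The operator $K^\dagger$ has the same form as $K$, so the analogous identity holds for $KK^\dagger$. By \eqref{eq:heis}, $J_\cC(K)=\theta^2F_{\tr}+(1-\theta^2)F_\Delta$.
\end{proof}

Put $\gamma=(1-q)\theta^2-q$. By \eqref{eq:dilation}, Lemma~\ref{lem:basic}(iii) and Proposition~\ref{prop:contraction},
\begin{align}\label{eq:gamma}
F_\cM-F_{\cM^c}=(1-q)(F_\cZ-F_\cC)-q(F_{\id}-F_{\tr})\le\gamma\,(F_{\id}-F_{\tr}).
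\end{align}
We have $F_{\id}\ge F_{\tr}$ by Lemma~\ref{lem:basic}(ii). So if $\gamma\le0$, then $\cM$ is dominated, and it is inert by Theorem~\ref{thm:criterion}.

For $\gamma>0$ we recall the code of \cite{LLS18}. Take $\rho=\diag(1-x,x)$ with $x\to0$. Then $S(\rho)=(1+o(1))\,x\log\frac1x$. The state $\cC(\rho)$ has determinant $(1-\theta^2)x(1-x)$, so its entropy is $(1-\theta^2+o(1))\,x\log\frac1x$. Thus
\[
S(\cM(\rho))-S(\cM^c(\rho))=(1-2q)S(\rho)-(1-q)S(\cC(\rho))=(\gamma+o(1))\,x\log\tfrac1x .
\]
This is positive for small $x$, and $Q(\cM)>0$ by \eqref{eq:Q}. \qed

\section{Proof of Theorem \ref{thm:depol}}

\subsection{Irrelevance at the cloning point}

Call $\cN_0$ a \emph{cloner} if it has a complement with output $B'C$ such that $\tr_C\circ\,\cN_0^c=\cN_0$, where $B'$ is a copy of $B$. A cloner is antidegradable. For every $H$ we have $J_{\cN_0^c}(H\otimes I_C)=J_{\cN_0}(H)$. If $H$ and $K$ are optimal for $\cN_0$ and $\cN_0^c$, Lemma~\ref{lem:basic}(i) therefore gives
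\[
F_{\cN_0^c}-F_{\cN_0}=\|K-H\otimes I_C\|^2_{\cN_0^c}.
\]
This is the analogue of \cite[Proposition 2]{ACGP21}: the gap vanishes exactly when the environment's optimal estimator can ignore $C$. The next proposition shows what such irrelevance implies.

\begin{prop}\label{prop:irrelevance}
Let $\cN$ be a unital channel on $\bC^d$, let $0<\kappa<1$, and suppose that $\cN_0=\cD_\kappa\circ\cN$ is a cloner. Suppose there are a test $(\alpha,\beta,Y)$ and an operator $H\ne0$ on $B'R$ with $\tr_{B'}H=0$ and
\begin{align}\label{eq:irr}
\cN_0^c(\alpha)\,(H\otimes I_C)+(H\otimes I_C)\,\cN_0^c(\beta)=\cN_0^c(Y).
\end{align}
Then $\cN$ is not dominated.
\end{prop}
\begin{proof}
Composing dilations of $\cN$ and $\cD_\kappa$ shows that $\cN^c$ is obtained from $\cN_0^c$ by a channel. By Lemma~\ref{lem:basic}(i), (ii) and \eqref{eq:irr},
\[
F_{\cN^c}\le F_{\cN_0^c}=J_{\cN_0^c}(H\otimes I_C)=J_{\cN_0}(H).
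\]
Since $H$ has zero partial trace, $\cD_\kappa^*(H)=\kappa H$. Moreover $\cD_\kappa^*(M)\ge\kappa M$ for all $M\ge0$. Hence
\[
J_{\cN_0}(H)\le2\kappa\re\tr H^\dagger\cN(Y)-\kappa\|H\|^2_\cN=J_\cN(\kappa H)-\kappa(1-\kappa)\|H\|_\cN^2 .
\]
As $\cN$ is unital, $\cN(\alpha)$ is positive definite, so $\|H\|_\cN>0$. Thus $F_{\cN^c}<F_\cN$.
\end{proof}

\subsection{Depolarizing channels}

Let $\ket\Omega=\sum_{i=0}^{d-1}\ket{ii}$, and consider the optimal cloning isometry \cite{Wer98}
\[
\ket\psi\mapsto\frac{\ket\psi_B\ket\Omega_{B'C}+\ket\psi_{B'}\ket\Omega_{BC}}{\sqrt{2(d+1)}}.
\]
Write $\Omega=\proj\Omega_{B'C}$, and let operators on $A$ act on $B'$. The output on $B'C$ is $T(\rho)/(2(d+1))$, where
\[
T(\rho)=\rho+\rho\,\Omega+\Omega\rho+\Omega\otimes\tr_A\rho .
\]
Since $\tr_CT(\rho)=(d+2)\rho+I\otimes\tr_A\rho$ and the isometry is symmetric in $B,B'$, the channel $\cN_0=\cD_{\lambda_0}$ with $\lambda_0=\frac{d+2}{2(d+1)}$ is a cloner. For $\lambda\le\lambda_0$, the channel $\cD_\lambda=\cD_{\lambda/\lambda_0}\circ\cN_0$ is a post-processing of $\cN_0$, hence antidegradable.

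Now take $R=\bC^d$, $\ket\xi=\ket{00}_{AR}$ and $\ket\chi=\sum_{j\ge1}\ket{jj}_{AR}$, and set
\[
\alpha=dI+(d+2)\proj\xi,\qquad\beta=2I+(d+2)\proj\chi,\qquad H=\ket\xi\bra\chi .
\]
Then $\tr_AH=0$. Direct multiplication gives
\begin{align*}
\alpha H&=(2d+2)H,&(\tr_A\alpha)H&=(d^2+d+2)H,\\
H\beta&=(d^2+d)H,&H(\tr_A\beta)&=(3d+2)H.
\end{align*}
As operators on $C$, we have $\bra\xi\Omega\ket\xi=\proj0$ and $\bra\chi\Omega\ket\chi=I-\proj0$. Hence
\[
\alpha\,\Omega H=d\,\Omega H+(d+2)H\otimes\proj0_C,\qquad
H\Omega\,\beta=2H\Omega+(d+2)H\otimes(I-\proj0)_C .
\]
Collecting terms,
\begin{align*}
T(\alpha)H&=(2d+2)H+(d+2)H\otimes\proj0_C+(d+2)^2\,\Omega H,\\
HT(\beta)&=(d^2+d)H+(d+2)H\otimes(I-\proj0)_C+(d+2)^2H\Omega .
\end{align*}
The sum is $(d+2)^2(H+\Omega H+H\Omega)=(d+2)^2\,T(H)$. So \eqref{eq:irr} holds with $Y=(d+2)^2H$.

For $\lambda>\lambda_0$, apply Proposition~\ref{prop:irrelevance} with $\cN=\cD_\lambda$ and $\kappa=\lambda_0/\lambda$. Theorem~\ref{thm:criterion} then gives part (i).

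\subsection{Pauli channels}

The following is proved in Appendix~\ref{apx:pauli}.

\begin{prop}\label{prop:pauli}
Let $\cN_0$ be a Pauli channel with $r_k=\sqrt{p_k}$ and $r_0=\max_kr_k$. If $r_0\le r_1+r_2+r_3$, then $\cN_0$ is a cloner. If equality holds and all $r_k>0$, then \eqref{eq:irr} holds for some test and some traceless $H\ne0$, with $R$ trivial.
\end{prop}

Let $\cN$ be a Pauli channel with $r_0>r_1+r_2+r_3$. The channel $\cD_\kappa\circ\cN$ has probabilities $\kappa p_k+(1-\kappa)/4$. These are positive for $\kappa<1$, and the first is still the largest. At $\kappa=0$ the inequality is strictly reversed, so equality holds for some $\kappa\in(0,1)$. Part (ii) follows from Propositions~\ref{prop:irrelevance} and~\ref{prop:pauli} and Theorem~\ref{thm:criterion}. \qed

\section{Proof of Theorem \ref{thm:criterion}}\label{sec:criterion}

We prove (i)$\Rightarrow$(ii)$\Rightarrow$(iii), and then that a channel violating (i) can be activated. Such a channel violates (iii), so this suffices. We use the identity
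\begin{align}\label{eq:log}
\int_0^\infty\frac{ds}{(a+sb)(x+s)}=\frac{\log a-\log(bx)}{a-bx}\qquad(a,b,x>0),
\end{align}
with the right side extended by continuity.

\subsection{Entropy as an integral of potentials}

Let $\rho,\rho'$ be positive definite states on $AR$. Let $(a_i,u_i)$ and $(b_j,v_j)$ be the eigenpairs of $\Phi(\rho)$ and $\Phi(\rho')$ on their common support. By Lemma~\ref{lem:basic}(i),
\[
F_\Phi(\rho,s\rho',\rho)-\frac1{1+s}=\sum_{i,j}|\langle u_i|v_j\rangle|^2\Big(\frac{a_i^2}{a_i+sb_j}-\frac{a_i}{1+s}\Big)
=s\sum_{i,j}\frac{|\langle u_i|v_j\rangle|^2\,a_i(a_i-b_j)}{(a_i+sb_j)(1+s)} .
\]
With \eqref{eq:log} this gives Kosaki's formula
\begin{align}\label{eq:kosaki}
D\big(\Phi(\rho)\,\|\,\Phi(\rho')\big)=\int_0^\infty\Big(F_\Phi(\rho,s\rho',\rho)-\frac1{1+s}\Big)\frac{ds}s .
\end{align}
Apply it with side information $UR$, to $\rho=\rho_{UAR}$ and $\rho'=\rho_U\otimes\rho_{AR}$. The left side is $I(U;BR)$ for $\Phi=\cN$ and $I(U;ER)$ for $\Phi=\cN^c$. So (i) implies (ii) for positive definite states, and for all states by continuity.

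Next, consider a product of $n$ channels and any input state on $UA_1\dots A_n$. Exchange the outputs one at a time. With $R_i=E_1\dots E_{i-1}B_{i+1}\dots B_n$,
\begin{align}\label{eq:hybrid}
I(U;B^n)-I(U;E^n)=\sum_{i=1}^n\big(I(U;B_iR_i)-I(U;E_iR_i)\big).
\end{align}
Suppose that each factor satisfies (ii) or is antidegradable. Then every term is at most zero, by (ii) or by data processing. By \eqref{eq:P}, (ii) implies (iii).

\subsection{Concentrating the integral}

A violation of (i) need not survive the integration in \eqref{eq:kosaki}, because the environment may be ahead at other values of $s$. The next proposition removes those values.

\begin{prop}\label{prop:local}
If $\cN$ is not dominated, there are a system $R'$ and states $\rho_+,\rho_-$ on $AR'$ such that $I(U;BR')>I(U;ER')$ when a uniform sign $U$ selects the input $\rho_U$.
\end{prop}
\begin{proof}
Fix a test $(\alpha,\beta,Y)$ with $F_\cN>F_{\cN^c}$. Put $f_\Phi(s)=F_\Phi(\alpha,s\beta,Y)$ and $\psi=f_\cN-f_{\cN^c}$. By Lemma~\ref{lem:basic}(i), $\psi$ is continuous and $O(1/(1+s))$. Also $\psi(1)>0$.

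\emph{Choice of a weight.} Consider the real span of the functions $s\mapsto1/(x+s)$, $x>0$, in $C_0([0,\infty))$. By partial fractions its closure is an algebra. This algebra separates points and vanishes nowhere, so it is all of $C_0([0,\infty))$ by the Stone--Weierstrass theorem. Approximate a nonzero bump function supported in $\{\psi>0\}$. Since $\psi(s)/(1+s)$ is integrable, we obtain $x_1,\dots,x_m>0$ and real $c_1,\dots,c_m$ with
\begin{align}\label{eq:weight}
\Gamma:=\int_0^\infty\psi(s)\frac{g(s)^2}{1+s}\,ds>0,\qquad\text{where } g(s)=\sum_{k=1}^m\frac{c_k}{x_k+s}.
\end{align}

\emph{A family of inputs.} Let $e_0,\dots,e_m$ be the standard basis of $\bC^{m+1}$, and let $c=\sum_{k\ge1}c_ke_k$. Put $R'=R\otimes(\bC\oplus\bC^{m+1})$. For a positive definite $\tau$ on $\bC^{m+1}$, define an operator on $AR'$ by
\[
\omega_\delta(\tau)=\begin{pmatrix}\alpha&\delta\,Y\otimes\bra c\\ \delta\,Y^\dagger\otimes\ket c&\beta\otimes\tau\end{pmatrix}.
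\]
It is affine in $\tau$, and positive definite for small $\delta$.

Write $S(M)=-\tr M\log M$ also for unnormalized $M$. If $M$ has eigenvalues $\mu_i>0$ and $L$ is Hermitian with zero diagonal in an eigenbasis of $M$, then
\[
S(M+\delta L)=S(M)-\frac{\delta^2}2\sum_{i,j}|L_{ij}|^2\,\frac{\log\mu_i-\log\mu_j}{\mu_i-\mu_j}+O(\delta^3).
\]
Apply this on the support of $M=\Phi(\alpha)\oplus(\Phi(\beta)\otimes\tau)$. Let $(a_i,u_i)$, $(b_j,v_j)$ and $(t_l,w_l)$ be the eigenpairs of $\Phi(\alpha)$, $\Phi(\beta)$ and $\tau$. The coefficient of $-\delta^2$ is
\[
\sum_{i,j,l}|\bra{u_i}\Phi(Y)\ket{v_j}|^2\,|\langle c|w_l\rangle|^2\,\frac{\log a_i-\log(b_jt_l)}{a_i-b_jt_l}.
\]
By \eqref{eq:log} and Lemma~\ref{lem:basic}(i), it follows that
\begin{align}\label{eq:expand}
S\big(\Phi(\omega_\delta(\tau))\big)={}&S(\Phi(\alpha))+(\tr\tau)\,S(\Phi(\beta))+(\tr\beta)\,S(\tau)\nonumber\\
&-\delta^2\int_0^\infty f_\Phi(s)\,\bra c(\tau+s)^{-1}\ket c\,ds+O(\delta^3).
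\end{align}

\emph{The two states.} Take
\[
\tau=\diag(1,x_1,\dots,x_m),\qquad L=\sum_{k\ge1}\big(\ket{e_0}\bra{e_k}+\ket{e_k}\bra{e_0}\big),\qquad\tau_\pm=\tau\pm\eta L,
\]
with $\eta>0$ small. The operators $\omega_\delta(\tau_\pm)$ have average $\omega_\delta(\tau)$ and a common trace $z$, which does not depend on $\delta$ or $\eta$. Let $\rho_\pm=\omega_\delta(\tau_\pm)/z$. Then $z$ times the information about $U$ in the output of $\Phi$ and $R'$ is
\[
S\big(\Phi(\omega_\delta(\tau))\big)-\tfrac12\sum_\pm S\big(\Phi(\omega_\delta(\tau_\pm))\big).
\]
In this combination the first two terms of \eqref{eq:expand} cancel, and the third does not depend on $\Phi$. Hence
\[
z\big(I(U;BR')-I(U;ER')\big)=\delta^2\int_0^\infty\psi(s)\,w_\eta(s)\,ds+O(\delta^3),
\]
where
\[
w_\eta(s)=\tfrac12\sum_\pm\bra c(\tau_\pm+s)^{-1}\ket c-\bra c(\tau+s)^{-1}\ket c .
\]
Let $G=(\tau+s)^{-1}$. The Neumann series gives
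\[
w_\eta(s)=\eta^2\bra cGLGLG\ket c+O\big(\eta^4(1+s)^{-5}\big),
\]
uniformly in $s\ge0$. Since $LGc=g(s)e_0$, the leading term is $\eta^2g(s)^2/(1+s)$. So the integral equals $\eta^2\Gamma+O(\eta^4)$. By \eqref{eq:weight}, we conclude by choosing first $\eta$ and then $\delta$ small enough.
\end{proof}

\subsection{Sending the side information through an erasure channel}

Suppose that $\cN$ is not dominated. Fix $\epsilon<1$ and $\nu>0$ with $2\nu<(1-\epsilon)\log2$. Below, $\cE$ is an erasure channel with erasure probability $\epsilon$ and sufficiently large dimension. Enlarging the dimension does no harm, since inputs can be restricted to a subspace.

Apply Lemma~\ref{lem:wiretap} to the states of Proposition~\ref{prop:local}, with the two outputs $BR'$ and $ER'$. We obtain $n$ and an encoding of a uniform bit $U$ into $A^nR'^n$ such that
\[
I(U;B^nR'^n)\ge\log2-\nu,\qquad I(U;E^nR'^n)\le\nu .
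\]
Send $A^n$ through $\cN^{\otimes n}$, and send $R'^n$ through one use of $\cE$. The receiver's information about $U$ is at least $(1-\epsilon)(\log2-\nu)$, which exceeds $\nu$. The environment's output is a post-processing of $E^nR'^n$, so its information is at most $\nu$.

We can therefore apply Lemma~\ref{lem:wiretap} again, now to $\cN^{\otimes n}\otimes\cE$ and its complement. This gives a tensor power $\cN'$ of that channel, from $A''$ to $B''$ with environment $E''$, and inputs $\rho_0,\rho_1$ with
\[
I(U;B'')\ge\log2-\nu,\qquad I(U;E'')\le\nu .
\]
Following \cite{SY08}, let $\ket{\psi_u}$ be a purification of $\rho_u$ on $A''C_0$, and put $C=C_0U$. Use the input $\frac12\sum_u\proj{\psi_u}\otimes\proj u_U$, sending $A''$ through $\cN'$ and $C$ through one more use of $\cE$. Given $U$, the state on $B''E''C_0$ is pure. Hence
\[
S(B''C)=\log2+S(E''|U),\qquad S(E''C)=\log2+S(B''|U).
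\]
The entropy of the erasure flag is the same for the receiver and the environment. So the coherent information is
\begin{align*}
&(1-\epsilon)\big(S(B''C)-S(E'')\big)+\epsilon\big(S(B'')-S(E''C)\big)\\
&\qquad=(1-\epsilon)\big(\log2-I(U;E'')\big)-\epsilon\big(\log2-I(U;B'')\big)\ \ge\ (1-\epsilon)\log2-\nu\ >\ 0 .
\end{align*}
Additional uses of $\cN$ or $\cE$ with pure inputs leave the coherent information unchanged, so we may make the numbers of uses of the two channels equal. By \eqref{eq:Q}, $Q(\cN\otimes\cE)>0$. \qed

\section{Other results}

\paragraph{An upper bound below the threshold.} The same argument gives
\[
Q(\cM)\le\gamma\log2\qquad\text{whenever }\gamma=(1-q)\theta^2-q\ge0 .
\]
Indeed, integrating \eqref{eq:gamma} by \eqref{eq:kosaki} yields
\[
I(U;BR)-I(U;ER)\le\gamma\,I(U;A|R)\le2\gamma\log2 .
\]
If $U$ purifies the input of $n$ uses, the coherent information is half of the left side of \eqref{eq:hybrid}. It is therefore at most $n\gamma\log2$, and \eqref{eq:Q} gives the bound.

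\paragraph{Zero capacity beyond no-cloning and PPT.} Let $0<\theta<1$ and $\frac{\theta^2}{1+\theta^2}\le q<\frac\theta{1+\theta}$. Then $\cM$ is inert by Theorem~\ref{thm:dephrasure}. It is not antidegradable, because the inputs $\ket\pm$ lead to trace distance $(1-q)\theta$ at the receiver and only $q$ at the environment. It is not PPT, because the partial transpose of its Choi matrix has the eigenvalue $-(1-q)\theta$. So the phenomenon of \cite{ZW26a} already occurs for a qubit input, on an open set of dephrasure parameters.

\paragraph{Limits of additive bounds.} Let $\bar Q\ge Q$ be an upper bound that is subadditive under tensor products and vanishes on the $50\%$ erasure channels of all dimensions. If $\cN$ can be activated, then $\bar Q(\cN)\ge Q(\cN\otimes\cE_{1/2,N})>0$ for some $N$. By Theorem~\ref{thm:depol}, no such bound can improve on the no-cloning threshold of a depolarizing or Pauli channel. We do not determine the unassisted threshold of these channels. If it lies strictly inside the non-antidegradable region, then every channel in between is superactivated by erasure channels.

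\begin{thebibliography}{99}

\bibitem{ACGP21} E.~Abbe, E.~Cornacchia, Y.~Gu and Y.~Polyanskiy. Stochastic block model entropy and broadcasting on trees with survey. \emph{COLT}, 2021. arXiv:2101.12601.

\bibitem{BL20} J.~Bausch and F.~Leditzky. Quantum codes from neural networks. \emph{New J. Phys.} 22:023005, 2020.

\bibitem{BOS12} F.~Brand\~ao, J.~Oppenheim and S.~Strelchuk. When does noise increase the quantum capacity? \emph{Phys. Rev. Lett.} 108:040501, 2012.

\bibitem{BDE98} D.~Bru\ss, D.~DiVincenzo, A.~Ekert, C.~Fuchs, C.~Macchiavello and J.~Smolin. Optimal universal and state-dependent quantum cloning. \emph{Phys. Rev. A} 57:2368, 1998.

\bibitem{CWY04} N.~Cai, A.~Winter and R.~Yeung. Quantum privacy and quantum wiretap channels. \emph{Probl. Inf. Transm.} 40:318--336, 2004.

\bibitem{Cer00} N.~Cerf. Pauli cloning of a quantum bit. \emph{Phys. Rev. Lett.} 84:4497, 2000.

\bibitem{CLS17} A.~Cross, K.~Li and G.~Smith. Uniform additivity in classical and quantum information. \emph{Phys. Rev. Lett.} 118:040501, 2017.

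\bibitem{CEM15} T.~Cubitt, D.~Elkouss, W.~Matthews, M.~Ozols, D.~P\'erez-Garc\'ia and S.~Strelchuk. Unbounded number of channel uses may be required to detect quantum capacity. \emph{Nat. Commun.} 6:6739, 2015.

\bibitem{Dev05} I.~Devetak. The private classical capacity and quantum capacity of a quantum channel. \emph{IEEE Trans. Inf. Theory} 51:44--55, 2005.

\bibitem{DSS98} D.~DiVincenzo, P.~Shor and J.~Smolin. Quantum-channel capacity of very noisy channels. \emph{Phys. Rev. A} 57:830, 1998.

\bibitem{EKPS00} W.~Evans, C.~Kenyon, Y.~Peres and L.~Schulman. Broadcasting on trees and the Ising model. \emph{Ann. Appl. Probab.} 10:410--433, 2000.

\bibitem{HRF22} C.~Hirche, C.~Rouz\'e and D.~Stilck Fran\c{c}a. On contraction coefficients, partial orders and approximation of capacities for quantum channels. \emph{Quantum} 6:862, 2022.

\bibitem{KR08} O.~Kern and J.~Renes. Improved one-way rates for BB84 and 6-state protocols. \emph{Quantum Inf. Comput.} 8:756--772, 2008.

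\bibitem{KM77} J.~K\"orner and K.~Marton. Comparison of two noisy channels. In \emph{Topics in Information Theory}, North-Holland, 1977.

\bibitem{Kos86} H.~Kosaki. Relative entropy of states: a variational expression. \emph{J. Operator Theory} 16:335--348, 1986.

\bibitem{LLS18} F.~Leditzky, D.~Leung and G.~Smith. Dephrasure channel and superadditivity of coherent information. \emph{Phys. Rev. Lett.} 121:160501, 2018.

\bibitem{LR99} A.~Lesniewski and M.~B.~Ruskai. Monotone Riemannian metrics and relative entropy on noncommutative probability spaces. \emph{J. Math. Phys.} 40:5702--5724, 1999.

\bibitem{MP18} A.~Makur and Y.~Polyanskiy. Comparison of channels: criteria for domination by a symmetric channel. \emph{IEEE Trans. Inf. Theory} 64:5704--5725, 2018.

\bibitem{SS12} G.~Smith and J.~Smolin. Detecting incapacity of a quantum channel. \emph{Phys. Rev. Lett.} 108:230507, 2012.

\bibitem{SSW08} G.~Smith, J.~Smolin and A.~Winter. The quantum capacity with symmetric side channels. \emph{IEEE Trans. Inf. Theory} 54:4208--4217, 2008.

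\bibitem{SY08} G.~Smith and J.~Yard. Quantum communication with zero-capacity channels. \emph{Science} 321:1812--1815, 2008.

\bibitem{Wat12} S.~Watanabe. Private and quantum capacities of more capable and less noisy quantum channels. \emph{Phys. Rev. A} 85:012326, 2012.

\bibitem{Wer98} R.~Werner. Optimal cloning of pure states. \emph{Phys. Rev. A} 58:1827, 1998.

\bibitem{ZW26a} C.~Zhu and X.~Wang. Quantum incapacity beyond no-cloning and PPT mechanisms. Preprint, 2026.

\bibitem{ZW26b} C.~Zhu and X.~Wang. Private communication via zero-private-capacity quantum channels. Preprint, 2026.

\end{thebibliography}

\appendix

\section{Preliminaries on capacities and the potential}\label{apx:prelim}

The capacities satisfy $Q\le P$, and they are given by \cite{Dev05,CWY04}
\begin{align}
Q(\cN)&=\sup_n\frac1n\max_{\rho_{A^n}}\big(S(B^n)-S(E^n)\big),\label{eq:Q}\\
P(\cN)&=\sup_n\frac1n\sup_{\rho_{UA^n}}\big(I(U;B^n)-I(U;E^n)\big),\label{eq:P}
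\end{align}
where $U$ is classical in \eqref{eq:P}. The quantity $S(B^n)-S(E^n)$ is the coherent information. We also use the direct part of the wiretap coding theorem, for a single secret bit.

\begin{lemma}[\cite{Dev05,CWY04}]\label{lem:wiretap}
Let $u\mapsto\rho_B^u$ and $u\mapsto\rho_E^u$ be two families of states, indexed by a finite alphabet, such that $I(U;B)>I(U;E)$ for some law of $U$. For every $\nu>0$ there are $n$ and a randomized encoding of a uniform bit $U'$ into words of length $n$ such that $I(U';B^n)\ge\log2-\nu$ and $I(U';E^n)\le\nu$.
\end{lemma}

The statement involves the two families only separately. It therefore applies to the overlapping systems $BR'$ and $ER'$.

\begin{lemma}\label{lem:basic}
Fix a test $(\alpha,\beta,Y)$ and a channel $\Phi$.
\begin{enumerate}[(i)]
\item The equation $\Phi(\alpha)H+H\Phi(\beta)=\Phi(Y)$ has a solution. Every solution satisfies $F_\Phi-J_\Phi(G)=\|G-H\|_\Phi^2$ for all $G$. If $(a_i,u_i)$ and $(b_j,v_j)$ are the eigenpairs of $\Phi(\alpha)$ and $\Phi(\beta)$ with nonzero eigenvalues, then
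\[
F_\Phi=\sum_{i,j}\frac{|\bra{u_i}\Phi(Y)\ket{v_j}|^2}{a_i+b_j}.
\]
\item $F_{\Psi\circ\Phi}\le F_\Phi$ for every channel $\Psi$.
\item $F_{w\Phi\oplus(1-w)\Phi'}=wF_\Phi+(1-w)F_{\Phi'}$ for $w\in[0,1]$ and every channel $\Phi'$ with input $A$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\alpha$ and $\beta$ are positive definite, $\Phi(\alpha)$ and $\Phi(\beta)$ have the same support as $\Phi(I)$. The operator $\Phi(Y)$ is supported there too. So the operator with entries
\[
\bra{u_i}H\ket{v_j}=\frac{\bra{u_i}\Phi(Y)\ket{v_j}}{a_i+b_j}
\]
solves the equation. For any solution $H$, completing the square gives $J_\Phi(G)=\|H\|_\Phi^2-\|G-H\|_\Phi^2$. This proves (i), and (iii) follows from the formula in (i).

For (ii), the Kadison--Schwarz inequality gives $\Psi^*(G^\dagger G)\ge\Psi^*(G)^\dagger\Psi^*(G)$, and likewise for $GG^\dagger$. Hence $J_{\Psi\circ\Phi}(G)\le J_\Phi(\Psi^*(G))$.
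\end{proof}

All complements of a channel are obtained from one another by channels. By (ii), $F_{\cN^c}$ does not depend on the choice of complement.

\section{Proof of Proposition \ref{prop:pauli}}\label{apx:pauli}

Let $\ket{\Omega_k}=(\sigma_k\otimes I)(\ket{00}+\ket{11})/\sqrt2$ be the Bell basis of $B'C$. If $r_0\le r_1+r_2+r_3$, the polygon inequality provides complex numbers $z_k$ with $|z_k|=r_k$ and $z_0=z_1+z_2+z_3$. The isometry $\sum_kz_k\sigma_k^\dagger\otimes\ket{\Omega_k}$ dilates $\cN_0$. Since $\bra{\Omega_k}\rho\otimes I\ket{\Omega_l}=\frac12\tr\sigma_k^\dagger\rho\sigma_l$, its complement is
\[
\cN_0^c(\rho)=2\Lambda(\rho\otimes I)\Lambda^\dagger,\qquad\Lambda=\sum_kz_k\proj{\Omega_k}.
\]
The operator $\Lambda$ commutes with each $\sigma_k\otimes\sigma_k$. So $\tr_C\circ\,\cN_0^c$ is Pauli covariant, and hence diagonal in the Pauli basis. Its eigenvalue on $X$ is
\[
\tr\big[(X\otimes I)\Lambda(X\otimes I)\Lambda^\dagger\big]=2\re(z_0\bar z_1+z_2\bar z_3).
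\]
Because $|z_0-z_1|=|z_2+z_3|$, this equals $p_0+p_1-p_2-p_3$, the eigenvalue of $\cN_0$ on $X$. The same computation applies to the other two Pauli operators. Thus $\cN_0$ is a cloner.

Now suppose that $r_0=r_1+r_2+r_3$ and all $r_k>0$, and take $z_k=r_k$. Omitting the factors $I_C$, equation \eqref{eq:irr} becomes
\begin{align}\label{eq:pauli}
\alpha\,\Lambda H\Lambda^{-1}+\Lambda^{-1}H\Lambda\,\beta=Y .
\end{align}
Put $u=r_0r_3$ and $v=r_1r_2$, and choose
\[
\zeta=\frac{v-u}{u+v},\qquad h_1=r_0r_1-r_2r_3,\qquad h_2=r_0r_2-r_1r_3,
\]
\[
\alpha=I+\zeta Z,\qquad\beta=I-\zeta Z,\qquad H=h_1X+h_2XZ .
\]
Then $\alpha,\beta$ are positive definite because $|\zeta|<1$. The operator $H$ is traceless, and it is nonzero because $h_1+h_2=(r_0-r_3)(r_1+r_2)>0$. We must show that the left side of \eqref{eq:pauli} acts on $B'$ alone.

Order the basis as $(\Omega_0,\Omega_3;\Omega_1,\Omega_2)$, and let $\Sigma=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. In $2\times2$ blocks,
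\[
X=\begin{pmatrix}0&I\\I&0\end{pmatrix},\quad
XZ=\begin{pmatrix}0&-\Sigma\\\Sigma&0\end{pmatrix},\quad
Z=\begin{pmatrix}\Sigma&0\\0&-\Sigma\end{pmatrix},\quad
\Lambda=\begin{pmatrix}\Lambda_e&0\\0&\Lambda_o\end{pmatrix},
\]
with $\Lambda_e=\diag(r_0,r_3)$ and $\Lambda_o=\diag(r_1,r_2)$. The diagonal blocks of the left side of \eqref{eq:pauli} vanish. Its lower left block is
\[
M=(I-\zeta\Sigma)\,\Lambda_o(h_1I+h_2\Sigma)\Lambda_e^{-1}+\Lambda_o^{-1}(h_1I+h_2\Sigma)\Lambda_e\,(I-\zeta\Sigma),
\]
and its upper right block is $\diag(1,-1)\,M^T\diag(1,-1)$. The entries of $M$ are
\begin{align*}
M_{11}&=h_1\frac{r_0^2+r_1^2}{r_0r_1}-\zeta h_2\frac{u+v}{r_0r_1},&
M_{12}&=h_2\frac{r_1^2+r_3^2}{r_1r_3}-\zeta h_1\frac{u+v}{r_1r_3},\\
M_{21}&=h_2\frac{r_0^2+r_2^2}{r_0r_2}-\zeta h_1\frac{u+v}{r_0r_2},&
M_{22}&=h_1\frac{r_2^2+r_3^2}{r_2r_3}-\zeta h_2\frac{u+v}{r_2r_3}.
\end{align*}
Multiplying out,
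\[
uv\,(M_{11}-M_{22})=uv\,(M_{21}-M_{12})=h_1h_2\big(u-v+\zeta(u+v)\big)=0 .
\]
So $M=y_1I+y_2\Sigma$ for some real $y_1,y_2$, and the upper right block is $y_1I-y_2\Sigma$. Hence \eqref{eq:pauli} holds with $Y=y_1X+y_2XZ$. \qed

\end{document}
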